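# The Cohn-Vossen inequality fails in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large even dimension we construct complete metrics of positive sectional curvature on $\mathbb R^n$ whose total Chern–Gauss–Bonnet curvature is any prescribed number in an exponentially long interval. Thus the Cohn-Vossen inequality does not extend to nonnegatively curved manifolds of high dimension. In the positive direction, we prove uniform $L^1$ bounds for all Lipschitz–Killing curvatures under a one-sided sectional curvature bound and suitable noncollapsing assumptions. We deduce that all intrinsic volumes converge when such manifolds converge to a Riemannian manifold of the same dimension.

## 1. Introduction

Let $e(g)$ be the Euler form of an even-dimensional Riemannian manifold, so that $\int_M e(g)=\chi(M)$ when $M$ is closed. On a manifold with boundary, the two sides differ by the integral of Chern's transgression form. Cibotaru [Ci] interprets this formula through Lefschetz duality and Thom forms of even and odd rank. We use such Thom forms to study the sign and the size of its terms.

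### The sign

Cohn-Vossen [CV] proved that
$$\int_M e(g)\le \chi(M) \tag{CV}$$
for complete surfaces of finite type whose total curvature exists. Does (CV) hold for complete manifolds with $\sec\ge0$ in all even dimensions? This question arises from work of Poor [Po] and Walter [W], and it appears in Yau's problem list [Y].

By [Po, W] the answer is yes in dimensions four and six, whenever the integral exists. In dimension four one also has $\int e(g)\ge0$. The proofs use the pointwise sign of Chern's boundary form on convex domains, and they work in all dimensions if the curvature operator is nonnegative. Recent sharp applications of Chern's formula likewise assume $n\le6$ [X] or a bound on the curvature operator [GLL]. Without a curvature assumption, (CV) fails in dimension four [DK].

Geroch [Ge] showed that $\sec>0$ does not force $e(g)\geq 0$ pointwise. This does not decide (CV), because a local change of metric does not change the total curvature. The recent counterexamples [HZ, Che] concern a different question of Yau, about scalar curvature integrals under $\mathrm{Ric}\ge0$.

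**Theorem A.** *There are $c_0>1$ and $n_0$ with the following property. For every even $n\ge n_0$ and every $t\in[-c_0^n,c_0^n]$, there is a smooth complete metric $g$ on $\mathbb R^n$, with positive sectional curvature and Euclidean volume growth, such that*
$$\int_{\mathbb R^n}|e(g)|<\infty,\qquad \int_{\mathbb R^n}e(g)=t .$$
*If only $\sec\geq 0$ is required, $e(g)$ can be taken compactly supported.*

Since $\chi(\mathbb R^n)=1$, both inequalities $0\le\int e(g)\le\chi$ fail, by exponentially large amounts.

### The size

Let $R^k$ be the $k$-th exterior power of the curvature tensor (see §2). Its trace is, up to a constant, the $k$-th Lipschitz–Killing curvature. On a closed manifold, the integral of this curvature is the intrinsic volume $V_{n-2k}$.

In a joint project with Petrunin, Alesker [A] conjectured that all $V_i$ are bounded in terms of the dimension, the diameter and a lower sectional curvature bound. He also conjectured that they converge along noncollapsing sequences. Besides volume and Euler characteristic, the known case is scalar curvature, $k=1$: boundedness is due to Petrunin [Pe], and convergence to Lebedeva–Petrunin [LP]. Under an upper curvature bound, Fujioka [F] proved boundedness for $k=1$ and conjectured convergence.

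**Theorem B.** *Let $M^n$ be complete, $p\in M$ and $\delta>0$. Assume one of the following.*

1. *$\sec\ge\kappa$ for some $\kappa\in[-1,0]$, and $\operatorname{vol}B(p,1)\ge(\frac12+\delta)v_\kappa$. Here $v_\kappa$ is the volume of the unit ball in the model space of curvature $\kappa$.*
2. *$\sec\le1$, $\operatorname{inj}\ge1$ and $\operatorname{vol}B(p,1)\le1/\delta$.*

*Then there are $\rho,C>0$, depending only on $n$ and $\delta$, such that*
$$\int_{B(p,\rho)}|R^k|\le C\qquad\text{for all }k\le n/2 .$$

Rescaling and covering give three consequences.

- If $n$ is even, $\sec\ge0$ and the asymptotic volume ratio is at least $\frac12+\delta$, then $\int_M|e(g)|\le C(n,\delta)$.
- The Alesker–Petrunin bound holds, even with absolute values under the integral, when balls of a fixed radius have at least $\frac12+\delta$ times the model volume.
- Fujioka's theorem holds for every $k$ under his original hypotheses $\sec\le1$, $\operatorname{inj}\ge r_0$, $\operatorname{vol}\le V$.

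**Theorem C.** *Let closed connected $n$-manifolds $M_j$ converge in the Gromov–Hausdorff sense to a closed Riemannian $n$-manifold $M$. Suppose that either $\sec_{M_j}\ge-1$, or $\sec_{M_j}\le1$ and $\operatorname{inj}M_j\ge r_0>0$. Then $V_i(M_j)\to V_i(M)$ for every $i$.*

Two things are left open. We do not determine the first dimension in which (CV) fails. We also do not prove the full Alesker–Petrunin conjectures, which allow collapse and singular limits.

The idea of Theorem A is to amplify Geroch's local negativity by tensor powers. His example yields an odd-rank Thom density with total mass close to $1$ and total variation $A>1$. On an $N$-fold product, the total variation is $A^N$. A product test function detects most of this growth, while its Hessian is only $O(N)$. It can therefore be inserted into a convex function.

## 2. Thom densities

We use the commutative algebra $\bigoplus_p\Lambda^pT^*M\otimes\Lambda^pT^*M$ of double forms, with product $(\alpha\otimes\beta)(\alpha'\otimes\beta')=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta')$. Symmetric $2$-tensors have bidegree $(1,1)$. The curvature tensor $R$ has bidegree $(2,2)$, and $R=g^2/2$ on the unit sphere. Write $[\,\cdot\,]$ for the coefficient of $d\mathrm{vol}\otimes d\mathrm{vol}$. Then
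$$[e^H]=\det H,\qquad e(g)=(2\pi)^{-n/2}[e^R]\,d\mathrm{vol}.$$
"Strictly convex" means that the Hessian is positive definite.

For a smooth function $u$ on an $n$-manifold, with $n$ of either parity, put
$$\tau_u=(2\pi)^{-n/2}e^{-|\nabla u|^2/2}\,[e^{R+\operatorname{Hess}u}]\,d\mathrm{vol}.$$
This is the pull-back by $\nabla u$ of the Mathai–Quillen Thom form $\mathcal U_M\in\Omega^n(TM)$. That form is closed and is multiplicative under direct sums [MQ]. The formula shows:

$(*)$ *$\tau_u$ vanishes wherever $R$ and $\operatorname{Hess}u$ have a common nonzero kernel vector.*

Since $R$ and $\operatorname{Hess}u$ are symmetric, so is the tensor
$$E_u(\xi,\eta)=(2\pi)^{-n/2}e^{-|\nabla u|^2/2}\,[(\xi\otimes\eta)\,e^{R+\operatorname{Hess}u}].$$
Cartan's homotopy formula, applied to the closed form $\mathcal U_M$, gives the transgression formula
$$\frac{d}{ds}\Big|_{s=0}\tau_{u+s\psi}=\operatorname{div}(E_u\nabla\psi)\,d\mathrm{vol}. \tag{1}$$

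Put $H=\operatorname{Hess}u$ and $w=(1+|\nabla u|^2)^{1/2}$. The graph metric $g+du^2$ has curvature $R+H^2/(2w^2)$ and volume form $w\,d\mathrm{vol}$. In this metric, $u$ has Hessian $H/w^2$. Hence a convex $u$ preserves $\sec\ge0$, and a strictly convex $u$ improves it to $\sec>0$.

For a standard Gaussian variable $Z$,
$$\mathbb E\,e^{-Z^2|\nabla u|^2/2+ZH}=w^{-1}e^{H^2/(2w^2)}.$$
Therefore, when $n$ is even,
$$e(g+du^2)=\mathbb E\,\tau_{Zu}. \tag{2}$$
In even dimensions $\tau_{-u}=\tau_u$, so from now on $Z$ denotes the *absolute value* of a standard Gaussian. We also put $\Phi(p)=(2\pi)^{-1/2}\int_0^pe^{-x^2/2}dx$.

## 3. A seven-dimensional building block

**Lemma 1.** *There is a metric $g_L$ on $L=S^6$, with $\int_L|e(g_L)|>2$, such that the following holds for all small $a>0$. There are a complete manifold $P\cong\mathbb R^7$ with $\sec\ge0$ and a smooth, positive, proper, convex function $r$ on $P$ such that $r^2$ is strictly convex and*
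$$\{r\ge1\}=\big([1,\infty)\times L,\ dr^2+a^2r^2g_L\big).$$

*Proof.* By [Ge] there is a six-dimensional algebraic curvature tensor with positive sectional curvature and negative Euler integrand. Realize it at the center $o$ of a small Riemannian ball $(B_0,g_0)$ on which $\sec>0$ and $d(o,\cdot)^2$ is smooth and strictly convex. For a small fixed $\varrho>0$ put
$$F(x,y)=d(o,x)^2+Ky^2-\varrho^2,\qquad Q=\{F\le0\}\subset B_0\times\mathbb R,\qquad L=\partial Q .$$
At the poles $(o,\pm\varrho/\sqrt K)$, the second fundamental form of $L$ tends to zero as $K\to\infty$. Fix $K$ so large that $e(g_L)<0$ there. Since $\int_Le(g_L)=2$, we get $\int_L|e(g_L)|>2$.

The metric $g_Q=g_0+dy^2+dF^2$ has $\sec>0$ and induces $g_L$ on $L$. The function $F$ is strictly convex for $g_Q$. For small $a$, the cone
$$\mathcal C=\big((0,\infty)\times Q,\ dr^2+a^2r^2g_Q\big)$$
has $\sec\ge0$.

Let $\vartheta$ be a smooth convex function on $[0,\infty)$ that is positive on $[0,1)$ and zero on $[1,\infty)$. Put $b=rF+\vartheta(r)$. Then
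$$\operatorname{Hess}b=\vartheta''dr^2+r\big(\operatorname{Hess}_QF+a^2(F+\vartheta')g_Q\big),$$
which is nonnegative for small $a$.

Let $P=\{b=0\}$. Where $r\ge1$, it is the cone over $L$, and $dF\ne0$. Where $r<1$, it is a graph over the interior of $Q$, and $\partial_rb=F+\vartheta'<0$. So $P$ is a smooth connected convex hypersurface, and it has $\sec\ge0$. The set $P\cap\{r\le1\}$ is compact because $\vartheta(r)/r\to\infty$ as $r\to0$. Thus $P$ is complete and $r$ is proper.

Since $\partial_rb\le0$ on $P$,
$$\operatorname{Hess}_Pr=\Big(\operatorname{Hess}_{\mathcal C}r-\frac{\partial_rb}{|\nabla b|^2}\operatorname{Hess}b\Big)\Big|_{TP}\ \ge\ \operatorname{Hess}_{\mathcal C}r\,\big|_{TP}.$$
Hence $r$ is convex and $\operatorname{Hess}_P(r^2/2)\ge g_P$. The proper function $r^2$ has exactly one critical point, a nondegenerate minimum, so $P\cong\mathbb R^7$. ∎

Fix a smooth convex function $h$ on $\mathbb R$ that is constant on $(-\infty,2]$, has $h''>0$ on $(2,3)$, and satisfies $h(t)=t$ for $t\ge3$. Then $h'\ge0$, and $\bar h(t):=h(t)-th'(t)$ is bounded and nonnegative.

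Consider the signed measures $m_Z=\tau_{Zh(r)}$ on $P$. They vanish on $\{r<2\}$ because $P$ has odd dimension, and on $\{r>3\}$ by $(*)$. Write $\|\cdot\|$ for total variation.

**Lemma 2.** *One can choose $a>0$, a number $A>1$ and a smooth function $\varphi:P\to[-1,1]$, equal to $1$ outside a compact subset of $\{2<r<3\}$, such that*
$$\|m_Z\|\le A,\qquad |m_Z(P)|\le A^{1/2}\qquad\text{for all }Z>0,$$
*and such that $\Lambda(Z):=\int\varphi\,dm_Z>A^{9/10}$ for all $Z$ in some open interval.*

*Proof.* On the cone with link metric $\gamma=a^2g_L$ we have
$$R=r^2(R_\gamma-\gamma^2/2),\qquad \operatorname{Hess}h(r)=h''dr^2+rh'\gamma .$$
Use $\lambda=Zh'(r)$ as a coordinate on $\{2<r<3\}$. Then $m_Z$ becomes the restriction to $(0,Z)\times L$ of the measure
$$m=(2\pi)^{-7/2}e^{-\lambda^2/2}\,\big[e^{R_L-a^2g_L^2/2+a\lambda g_L}\big]\,d\lambda\,d\mathrm{vol}_L$$
on $(0,\infty)\times L$.

As $a\to0$, $m$ converges in total variation to $d\Phi\otimes e(g_L)$. Hence $A:=\|m\|$ tends to $\frac12\int|e(g_L)|>1$, while $m_Z(P)$ tends to $2\Phi(Z)\in[0,1]$ uniformly in $Z$. This gives the first two assertions for small $a$.

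Now choose $Z_0$ with $\|m_{Z_0}\|>A^{9/10}$, and let $\varphi$ approximate the sign of $m_{Z_0}$ in $L^1(|m_{Z_0}|)$. The last assertion follows because $\Lambda$ is continuous. ∎

## 4. Proof of Theorem A

Write the large even number $n$ as $7N+k+1$, with $N$ even and $k\in\{1,3,\dots,13\}$. In this section, $c$ and $C$ denote positive constants independent of $N$, $Z$ and $s$.

Fix a smooth positive even function $\omega$ with $\omega(z)=|z|$ for $|z|\ge1$ and $\omega''>0$ on $(-1,1)$. Let $P_0$ be flat $\mathbb R^k$, with the function $r=\omega(|x|)$. Let $P_1,\dots,P_N$ be copies of $P$, and put
$$X=P_0\times P_1\times\dots\times P_N,\qquad r_i=r(x_i).$$
On $P_0$, the measure $m_Z^0=\tau_{Zh(r)}$ is nonnegative and supported in $\{2\le r\le3\}$. Its mass $G(Z)\in(0,1)$ is the Gaussian measure of the ball of radius $Z$.

Our metrics will be graph metrics over the Riemannian product $(X\times\mathbb R,g)\cong\mathbb R^n$.

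### Step 1. A family of convex functions

Put $\varepsilon=A^{-N/5}$. For $|s|\le\varepsilon$ define functions on $X$ by
$$v_s=1+\sum_{i=0}^Nh(r_i)+s\psi,\qquad \psi=\prod_{i=1}^N\varphi(x_i),\qquad q_s=v_s-\sum_{i=0}^N r_i\partial_{r_i}v_s .$$
The $i$-th term of the last sum is understood to be zero where $r_i<2$.

We have $|\operatorname{Hess}\psi(\xi,\xi)|\le CN\sum|\xi_i|^2$, where the sum runs over those $i$ with $x_i\in\operatorname{supp}(\varphi-1)$. On that support, $\operatorname{Hess}h(r)\ge c\,g_P$. So $v_s$ is convex for large $N$. Also $q_s=1+\sum\bar h(r_i)+O(N|s|)$, so $0\le q_s\le CN$.

For $\zeta\ge1$ put $\hat v_s(x,\zeta)=\zeta\,v_s(x/\zeta)$. Here $x/\zeta$ means that each radial coordinate is divided by $\zeta$, and $h,\varphi$ take their constant inner values when $r_i<2\zeta$.

The function $\hat v_s$ is convex. To see this, work near a given point and put
$$Y=\zeta\partial_\zeta+\sum_{i:\,r_i>1}r_i\partial_{r_i}.$$
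Locally, $\hat v_s$ is independent of the factors omitted from this sum. On the remaining factors $\nabla Y=\mathrm{Id}$. Differentiating $Y\hat v_s=\hat v_s$ shows that $Y$ lies in the kernel of $\operatorname{Hess}\hat v_s$. The vector $Y$ is transverse to the slices $\zeta=\text{const}$. On each slice $\hat v_s$ is convex, because dilations of cones are homotheties. This proves convexity. Note that $Y$ also lies in the kernel of the curvature tensor.

Since $\partial_\zeta\hat v_s=q_s(x/\zeta)\ge0$, the function
$$u_s(x,z)=\hat v_s(x,\zeta(z)),\qquad \zeta(z)=1+\varepsilon\omega(z),$$
is smooth, convex and Lipschitz on $X\times\mathbb R$. So $g_s=g+du_s^2$ is complete and has $\sec\ge0$. It has Euclidean volume growth because it is bi-Lipschitz to $g$.

### Step 2. The total curvature as a boundary integral

Where $|z|>1$, the function $\zeta$ is affine, and $(*)$ applies to $Y$. Where some $r_i>3\zeta$, the function $u_s$ is $r_i$ plus a function of the other variables, and $(*)$ applies to $\partial_{r_i}$. Thus all $\tau_{Zu_s}$ are supported in one compact set. By (2), so is $e(g_s)$. In particular, $T(s):=\int e(g_s)$ is continuous in $s$.

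By multiplicativity of the Thom form,
$$\tau_{Zu_s}=(Z\nabla^Xu_s)^*\mathcal U_X\wedge d\,\Phi(Z\partial_zu_s),$$
and the first factor is closed. Apply Stokes' theorem on $\{|z|\le2,\ \text{all }r_i\le\ell\}$, with $\ell$ large.

On the face $r_i=\ell$ the first factor vanishes, because it contains $(Z\partial_r)^*\mathcal U_{P_i}=\tau_{Zr}=0$. On the faces $z=\pm2$ it is the Thom density of $Z\hat v_s(\cdot,\zeta(2))$. This density vanishes unless all $r_i/\zeta(2)$ lie in $[2,3]$, and a dilation identifies it with $\tau_{Zv_s}$. On these two faces, $\partial_zu_s=\pm\varepsilon q_s(x/\zeta(2))$. Hence (2) gives
$$T(s)=2\,\mathbb E\int_X\Phi(Z\varepsilon q_s)\,\tau_{Zv_s}. \tag{3}$$

### Step 3. Total variation

Define functions $\alpha_Z(\cdot,\mu)$ and $\beta_Z(\cdot,\mu)$ on $P$ by
$$\alpha_Z(\cdot,\mu)\,d\mathrm{vol}=\tau_{Z(h(r)+\mu\varphi)},\qquad \beta_Z(\cdot,\mu)=Z\,E_{Z(h(r)+\mu\varphi)}(d\varphi,d\varphi).$$
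Both are supported in $\{2\le r\le3\}$. Put $\varphi_i=\varphi(x_i)$ and
$$\mu_i=s\prod_{l\ne i}\varphi_l,\qquad s_{ij}=s\prod_{l\ne i,j}\varphi_l\quad(i\neq j),\qquad s_{ii}=0.$$

For $i\geq1$, the $i$-th component of $\nabla v_s$ is $\nabla h(r)+\mu_i\nabla\varphi$. The $i$-th diagonal block of $\operatorname{Hess}v_s$ is $\operatorname{Hess}h(r)+\mu_i\operatorname{Hess}\varphi$. The off-diagonal part is $\sum s_{ij}\,d\varphi_i\otimes d\varphi_j$.

Expand the exponential of the off-diagonal part in minors. Only principal minors contribute to the top degree, because all the other terms have equal left and right degree in each factor. Therefore
$$\tau_{Zv_s}=m^0_Z\otimes\sum_{J\subset\{1,\dots,N\}}\det(s_{ij})_{i,j\in J}\prod_{i\in J}\beta_Z(x_i,\mu_i)\prod_{i\notin J}\alpha_Z(x_i,\mu_i)\,d\mathrm{vol}. \tag{4}$$
The determinant has absolute value at most $(N|s|)^{|J|}$. The right side is an entire function of $s$, and we use it to define $\tau_{Zv_s}$ for complex $s$.

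Each of $\alpha_Z,\beta_Z$ is a Gaussian factor times a polynomial of degree at most $7$ in $Z$. For $Z\le N$ and complex $|\mu|\le N^{-10}$, the Gaussian factor is bounded, and
$$|\alpha_Z(x,\mu)-\alpha_Z(x,0)|\le CN^9|\mu|,\qquad|\beta_Z(x,\mu)|\le CN^7 .$$
So for $|s|\le N^{-10}$, the sum in (4) is bounded in absolute value by
$$\prod_{i=1}^N\Big(|\alpha_Z(x_i,0)|+\frac CN\mathbf 1_{\{2\le r_i\le3\}}\Big).$$
It follows that
$$\|\tau_{Zv_s}\|\le(A+C/N)^N\le CA^N\qquad(Z\le N,\ s\in\mathbb C,\ |s|\le N^{-10}). \tag{5}$$

For $Z>N$ and real $|s|\le\varepsilon$, formula (4) gives $\|\tau_{Zv_s}\|\le(CZ^7)^N$. Since $Z$ has a Gaussian tail, the range $Z>N$ contributes $o(1)$ to (3).

### Step 4. The first variation

Put $W_Z(s)=\int_Xq_s\,\tau_{Zv_s}$. At $s=0$ the measure is a product, so Lemma 2 gives
$$|W_Z(0)|\le CNA^{N/2}. \tag{6}$$
We claim that
$$W_Z'(0)=G(Z)\Lambda(Z)^N. \tag{7}$$

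Let $\dot m=\partial_\mu\alpha_Z(\cdot,0)\,d\mathrm{vol}$ and $E=E_{Zh(r)}$. By (1), $\dot m=Z\operatorname{div}(E\nabla\varphi)\,d\mathrm{vol}$. In particular, $\int_P\dot m=0$.

On the cone, $R+Z\operatorname{Hess}h(r)$ equals $Zh''dr\otimes dr$ plus purely tangential terms. Hence
$$E(dr,d\varphi)=\partial_r\varphi\,E(dr,dr),\qquad m_Z=Zh''E(dr,dr)\,d\mathrm{vol}.$$
Since $\bar h'(r)=-rh''(r)$, integration by parts gives
$$\int_P\bar h(r)\,\dot m=\int_Pr\,\partial_r\varphi\;dm_Z=:I .$$

By (4), the derivative of $\tau_{Zv_s}$ at $s=0$ is
$$m_Z^0\otimes\sum_{i=1}^N\dot m(x_i)\prod_{j\ne i}(\varphi m_Z)(x_j).$$
Integrate $q_0=1+\sum\bar h(r_i)$ against this measure. Because $\int\dot m=0$, the result is $GN\Lambda^{N-1}I$. On the other hand,
$$\int_X\partial_sq_s\;\tau_{Zv_0}=G\big(\Lambda^N-N\Lambda^{N-1}I\big).$$
Adding the two contributions proves (7).

### Step 5. Conclusion for nonnegative curvature

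By (5) and Cauchy's estimates, for $Z\le N$ and $|s|\le\varepsilon$,
$$W_Z(s)=W_Z(0)+sW_Z'(0)+O(N^{21}A^N\varepsilon^2).$$
Insert $\Phi(p)=(2\pi)^{-1/2}p+O(|p|^3)$ into (3). By (5), the cubic error contributes $O(N^3\varepsilon^3A^N)$. Using (6), (7) and $\varepsilon=A^{-N/5}$, we obtain
$$T(s)=\sqrt{2/\pi}\;\varepsilon s\;\mathbb E\big[Z\,G(Z)\Lambda(Z)^N\mathbf 1_{Z\le N}\big]+O(N^{21}A^{2N/5}).$$

Since $N$ is even, the integrand of the expectation is nonnegative. By Lemma 2, the expectation is at least $cA^{9N/10}$. Thus, for large $N$,
$$T(\varepsilon)\ge cA^{N/2},\qquad T(-\varepsilon)\le-cA^{N/2}. \tag{8}$$
The intermediate value theorem now proves the version of Theorem A with $\sec\ge0$ and compactly supported Euler form, with $c_0=A^{1/15}$.

### Step 6. Positive curvature

Fix $N$. Enumerate as $\zeta_1,\zeta_2,\dots$ the functions $\nu\,(1+\varepsilon l\,\omega(z/l))$, where $\nu$ is a positive rational and $l$ is a positive integer. Put
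$$w_j=\zeta_j+\sum_{i=0}^N\zeta_j\,h(r_i/\zeta_j).$$
The function $(t,\zeta)\mapsto\zeta h(t/\zeta)$ is convex and nondecreasing in both variables. So each $w_j$ is convex. It is also Lipschitz.

At any given point, the Hessians of the $w_j$ have no common nonzero kernel vector. Indeed, some $\zeta_j''$ is positive at the point, so such a vector has no $z$-component. For each $i$, some $j$ has $r_i/\zeta_j\in(2,3)$. Since $r_i$ is convex and $r_i^2$ is strictly convex on $P_i$, the $i$-th component vanishes too.

Consider a finite sum $u_s+\sum_{j\le J}a_jw_j$. For large $|z|$, the functions $\zeta,\zeta_1,\dots,\zeta_J$ are proportional, affine and at least $1$. So the same vector $Y$ lies in the kernel of all the Hessians. As in Step 2, the Euler form of the graph metric is supported in a compact set depending only on $J$. It therefore depends continuously in $L^1$ on $(s,a_1,\dots,a_J)$.

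Choose $a_J>0$ successively, so small that:

- adding $a_Jw_J$ changes the Euler form by less than $2^{-J}$ in $L^1$, for all $|s|\le\varepsilon$;
- the Lipschitz constant of $a_Jw_J$, and its $C^J$ norm on the ball of radius $J$ about a fixed point, are less than $2^{-J}$.

Then $u_s+\sum_ja_jw_j$ is smooth, Lipschitz and strictly convex. Its graph metric is complete, has $\sec>0$, and has Euclidean volume growth. Its Euler form is integrable, and the integral is continuous in $s$ and within $1$ of $T(s)$. Together with (8), this proves Theorem A. ∎

## 5. Proof of Theorem B

We say that smooth functions $f_1,\dots,f_N$ on a ball form a *convex frame* if
$$N\le C,\qquad|\nabla f_i|\le C,\qquad\operatorname{Hess}f_i\ge g,\qquad\max_idf_i(\xi)\ge c|\xi|\ \text{ for all tangent vectors }\xi .$$
No upper bound on the Hessians is assumed.

**Lemma 3.** *Under either hypothesis of Theorem B, a ball about $p$ carries a convex frame. Its radius and constants depend only on $n$ and $\delta$.*

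*Proof.* It suffices to find functions with $\operatorname{Hess}f_i\ge-Cg$ and the other three properties. Indeed, following Perelman's convexification idea, put
$$\Theta=K^{-1}\sum_ie^{K(f_i-f_i(p))}\quad\text{on }B(p,1/K).$$
Then $|\nabla\Theta|\le C$ and $\operatorname{Hess}\Theta\ge(cK-C)g$, with $c,C$ independent of $K$. Add a small fixed multiple of $\Theta$ to each $f_i$, and then take $K$ large.

*Hypothesis 2.* Let $\{q_i\}$ be a maximal $\eta$-separated subset of $\partial B(p,1/2)$. Its cardinality is bounded, by Günther's volume comparison. For small $\eta$, the functions $f_i=d(q_i,\cdot)$ are smooth and convex on $B(p,\eta)$. If $\xi$ is a unit vector at $x\in B(p,\eta)$, then $\exp_x(-\xi/2)$ lies within $2\eta$ of some $q_i$. Rauch's theorem gives $df_i(\xi)\ge1-C\eta\ge\frac12$.

*Hypothesis 1.* Let $\mathcal Q$ be a maximal $\eta$-separated subset of $B(p,1)\setminus B(p,2\eta)$. We claim that the following holds for some $\eta=\eta(n,\delta)$. For each unit vector $\xi$ at a point $x\in\bar B(p,\eta)$, there is $q\in\mathcal Q$ such that every unit-speed minimal geodesic $\gamma$ from $x$ to $q$ has $\langle\gamma'(0),\xi\rangle>\eta$.

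Suppose not, and take counterexamples with $\eta\to0$. For each $q$, choose a geodesic with $\langle\gamma'(0),\xi\rangle\le\eta$. By Toponogov's hinge theorem, these geodesics define a noncontracting map from $\mathcal Q$ into a $C\eta$-neighborhood of a model half-ball of radius one. A subsequence of the manifolds converges to an $n$-dimensional Alexandrov space, and the volumes of the unit balls converge [BGP]. In the limit, the unit ball admits a noncontracting map into a closed model half-ball. Its volume is then at most half the model volume, a contradiction.

The functions $f_q=-d(q,\cdot)$ are $1$-Lipschitz and uniformly semiconvex on $B(p,3\eta/2)$. Their number is bounded by Bishop–Gromov. For $(x,\xi,q)$ as in the claim, the first variation formula gives
$$f_q(x)-f_q(\exp_x(-t\xi))>\eta t\qquad\text{for all small }t>0.$$
By compactness, finitely many values of $t$ suffice for all $(x,\xi)$, and they can be taken as small as we like. So these inequalities persist under sufficiently close uniform approximation.

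Greene–Wu smoothing [GW] provides smooth approximations with $|\nabla f_q|\le2$ and $\operatorname{Hess}f_q\ge-Cg$. For these, $df_q(\xi)\ge\eta-Ct\ge\eta/2$. ∎

For algebraic curvature tensors, write $S\preceq S'$ if $S(\xi,\eta;\xi,\eta)\le S'(\xi,\eta;\xi,\eta)$ for all $\xi,\eta$. If $H>0$ and $(e_i)$ is an $H$-orthonormal basis, put
$$\operatorname{tr}_HS=\sum_{i<j}S(e_i,e_j;e_i,e_j),\qquad\text{so that}\qquad[Se^H]=\operatorname{tr}_HS\cdot\det H .$$
If $S\succeq0$, then $[Se^H]$ is nonnegative. It is also nondecreasing in $H$, because its derivative in the direction $\xi\otimes\xi$, for a unit covector $\xi$, is the same expression on $\ker\xi$.

For the rest of this section, assume that $\sigma\sec\ge-1$ for a fixed sign $\sigma=\pm1$. Assume also that $f_1,\dots,f_N$ is a convex frame on $B(p,8\rho)$, with $\rho\le1/32$. Put $H_0=\sum\operatorname{Hess}f_i$. Constants depend only on $n$, $\rho$ and the constants of the frame.

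**Lemma 4.** $\displaystyle\int_{B(p,\rho)}\big[(2H_0^2+\sigma R)\,e^{H_0}\big]\le C.$

*Proof.* For $\theta\in\mathbb R^N$ put $u_\theta=\sum\theta_if_i$ and $H_\theta=\operatorname{Hess}u_\theta$. The linear map $A_x:\theta\mapsto\nabla u_\theta(x)$ is onto $T_xM$, with singular values in $[c,C]$.

The convex hull of the $\nabla f_i(x)$ contains the ball of radius $c$ about $0$. Hence $-2\sum\nabla f_i=\sum a_i\nabla f_i$ for some $a_i\in[0,C]$. It follows that, for a suitable constant $C_1$, the set $\ker A_x\cap[1,C_1]^N$ contains a unit ball of $\ker A_x$.

Let $\Theta_0$ be the set of $\theta\in[1,C_1]^N$ for which $u_\theta$ has a critical point in $\bar B(p,\rho)$. Suppose $\theta$ lies within a small constant distance $c_1$ of $\Theta_0$. Then all $\theta_i\ge\frac12$, so $H_\theta\ge g/2$. Moreover $|\nabla u_\theta|\le\rho/8$ somewhere in $\bar B(p,\rho)$. By convexity, $u_\theta$ has exactly one critical point in $B(p,4\rho)$. It is a nondegenerate minimum and lies in $\bar B(p,3\rho/2)$.

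Let $\chi\geq0$ be a cutoff equal to $1$ on $B(p,2\rho)$ and supported in $B(p,3\rho)$. Let $\gamma_t$ be the Gaussian density of variance $t$ on $T_xM$. Uniformly in such $\theta$, as $t\to0$,
$$\int\chi\,\tau_{u_\theta/\sqrt t}=\int\chi\,\gamma_t(A_x\theta)\,[e^{tR+H_\theta}]\,d\mathrm{vol}=1+O(t^2). \tag{9}$$
Indeed, the limit is $1$ by Laplace's method. By (1), the $t$-derivative is an integral over $\operatorname{supp}d\chi$, where it is exponentially small. The constant in $O(t^2)$ may depend on $M$, since we only compare Taylor coefficients.

For a function $\Xi(x,\theta)$ put
$$\mathcal I(\Xi)=\int\frac{\chi(x)}{\sqrt{\det A_xA_x^*}}\int_{\ker A_x}\Xi(x,\theta)\,d\theta\,d\mathrm{vol}(x).$$
Let $\Delta_x=\sum_a\partial_{b_a}^2$ act in the variable $\theta$, where $b_a=A_x^*(A_xA_x^*)^{-1}e_a$ and $(e_a)$ is an orthonormal basis of $T_xM$. Note that $|b_a|\le C$.

Multiply (9) by a smooth function $w(\theta)$ supported in the $c_1$-neighborhood of $\Theta_0$, and integrate in $\theta$. Expand the Gaussian as $\gamma_t=\delta_0+\frac t2\Delta\delta_0+O(t^2)$. The coefficients of $t^0$ and $t^1$ give
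$$\mathcal I(w\det H_\theta)=\int w\,d\theta,\qquad \mathcal I\big(w\,[Re^{H_\theta}]\big)=-\tfrac12\,\mathcal I\big(\Delta_x(w\det H_\theta)\big). \tag{10}$$

Choose two such functions $w,\tilde w\geq 0$ with bounded $C^2$ norms, where $w=1$ on $\Theta_0$ and $\tilde w=1$ on $\operatorname{supp}w$. Since $0\le\operatorname{Hess}f_i\le2H_\theta$,
$$|\Delta_x(w\det H_\theta)|\le C\tilde w\det H_\theta .$$
Apply the first identity of (10) to $w$ and $\tilde w$, and the second to $w$. Since $[H^2e^H]=n(n-1)\det H$, we obtain
$$\mathcal I\big(w\,[(8H_\theta^2+\sigma R)e^{H_\theta}]\big)\le C.$$
The integrand is nonnegative. For $x\in B(p,\rho)$, there is a unit ball in $\ker A_x$ on which $w=1$ and $H_\theta\ge H_0$. Monotonicity finishes the proof. ∎

We now upgrade this estimate, which is linear in $R$, to all powers of $R$. The use of a Monge–Ampère equation for such an upgrade is modeled on Serre's compensated integrability [Se].

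**Proposition 5.** *Put $S=g^2+\sigma R+H_0^2$. Let $T$ be a continuous field of algebraic curvature tensors with $-S\preceq T\preceq S$. Then $\int_{B(p,\rho/2)}|T^k|\le C$ for all $k\le n/2$.*

*Proof.* If $n$ is odd, pass to $M\times\mathbb R$ with the frame $f_i\pm z+z^2$. So it suffices to treat even $n$ and to bound the integral over $B(p,\rho)$. Define the upper semicontinuous function
$$D(x)=\inf_{H>0}\,(\operatorname{tr}_HS)^{n/2}\det H .$$

*Pointwise bound.* We show that $|T^k|\le CD$. The expression defining $D$ is invariant under scaling of $H$, so let $\operatorname{tr}_HS=1$. The sectional values of $S$ with respect to $H$ then lie in $[0,1]$. Sectional values control an algebraic curvature tensor, so $|T|_H\le C$.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $H$ with respect to $g$. Then $|T^k|\le C\lambda_1\cdots\lambda_{2k}$. Since $S\succeq g^2/2$, we have $\lambda_i\lambda_j\ge1$ for $i\ne j$. As $n-2k$ is even, $\lambda_1\cdots\lambda_{2k}\le\det H$. Taking the infimum over $H$ gives the bound.

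It remains to prove that $\int_{B(p,\rho)}D\le C$.

*Covering.* At each point, some $n$ of the functions, say $f=(f_1,\dots,f_n)$, satisfy $|\det df|\ge c$. A small fixed multiple of $-\sum_{i\le n}\nabla f_i$ is a convex combination of all the gradients. Round the coefficients to fractions with a large fixed denominator. This gives a convex combination $f_0$ of the $f_i$, taken from a list of bounded length, such that
$$|\det df|\ge c,\qquad-\nabla f_0\in\sum_{i\le n}\mathbb R_{\ge0}\nabla f_i .$$
So $\bar B(p,\rho)$ is covered by boundedly many compact sets $\Omega$, on each of which these two conditions hold for fixed $f$ and $f_0$.

The map $f$ is injective on $\Omega$. Suppose that $f(x)=f(x')$ with $x\ne x'$, and let $\xi$ be the initial vector of a minimal geodesic from $x$ to $x'$. Strict convexity gives $df_i(\xi)<0$ for $1\le i\le n$. Thus $df_0(\xi)\ge0$, and so $f_0(x')>f_0(x)$. Exchanging $x$ and $x'$ gives a contradiction.

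*Transport.* Let $m=\int_\Omega D$, and suppose $m>0$. The probability measure $\mu=m^{-1}f_*(D\,d\mathrm{vol}|_\Omega)$ has density $D/(m|\det df|)$ at the point $f(x)$.

By Brenier [Br], there is a convex function $\Psi$ on $\mathbb R^n$ whose gradient takes values in $[0,1]^n$ and pushes $\mu$ to Lebesgue measure on the cube. By McCann [Mc], its Alexandrov Hessian has determinant equal to the density of $\mu$, $\mu$-almost everywhere.

Let $\Psi_j$ be mollifications of $\Psi$. Their Hessians converge almost everywhere to that of $\Psi$. Put $u_j=\Psi_j\circ f$. Since $\partial_i\Psi_j\in[0,1]$,
$$|\nabla u_j|\le C,\qquad\operatorname{Hess}u_j\ge f^*(\operatorname{Hess}\Psi_j)\ge0 .$$
Append $f_1+u_j$ to the frame, and let $H_j\geq H_0$ be the new sum of Hessians. Then $S\preceq2H_j^2+\sigma R$, and $\liminf_j\det H_j\ge cD/m$ almost everywhere on $\Omega$. Lemma 4, the definition of $D$ and Fatou's lemma give
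$$C\ge\liminf_j\int_\Omega[Se^{H_j}]\ge\liminf_j\int_\Omega D^{2/n}(\det H_j)^{1-2/n}\ge c\,m^{2/n}.$$
Hence $m\le C$. ∎

Theorem B follows from Lemma 3 and Proposition 5 with $T=R$.

## 6. Proof of Theorem C

We use the standard construction of almost isometries from distance functions, keeping track of second derivatives.

Choose $r_1>0$ small compared with $1$, with $\operatorname{inj}M$ and, in the second case, with $r_0$. Let $\phi$ be a smooth function that equals $1$ on $[0,r_1/4]$, equals $0$ on $[r_1,\infty)$, and has $\phi'<0$ in between. For a sufficiently dense finite set $\{q_a\}\subset M$, the map $\iota=(\phi(d(q_a,\cdot)))_a$ is a smooth embedding into Euclidean space. Let $\pi$ be the smooth retraction of a tubular neighborhood onto $M$.

Lift $q_a$ to $q_a^j\in M_j$, and let $d_a^j=d(q_a^j,\cdot)$. In the case of a lower curvature bound, smooth $d_a^j$ by Greene–Wu convolution at a sufficiently small scale. For large $j$ define
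$$F_j=\pi\circ(\phi(d_a^j))_a:\ M_j\to M .$$

Suppose $x_j\to x$, and consider the points $q_a$ at distance between $r_1/8$ and $2r_1$ from $x$. The angles at $x_j$ between minimal geodesics to the corresponding $q_a^j$ converge to the angles at $x$. Indeed, angles are semicontinuous under either curvature bound. Applying this also to the supplementary angles gives convergence, since short geodesics in $M$ extend uniquely.

Hence the Gram matrices of the gradients $\nabla\phi(d_a^j)$ converge uniformly to those on $M$. It follows that
$$\|F_j^*g-g_j\|_{C^0(g_j)}\to0 .$$
In particular, $F_j$ is a covering map. The diameters of its fibers tend to zero, and short loops in $M$ are contractible. So $F_j$ is a diffeomorphism for large $j$.

After a fixed rescaling, Lemma 3 therefore applies at every point of $M_j$, with uniform constants. The relevant functions $-\sigma d_a^j$ are uniformly Lipschitz and uniformly semiconvex. Append the functions $-\sigma d_a^j+Cf_1$ to each local frame. The chain rule then gives
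$$|\nabla dF_j(\xi,\xi)|\le CH_0(\xi,\xi).$$

For $0<t<1$, the metric $g_{j,t}=(1-t)g_j+tF_j^*g$ is the induced metric on the graph of $F_j$ in $(M_j,(1-t)g_j)\times(M,tg)$. Each component of the second fundamental form of this graph lies between $-CH_0$ and $CH_0$. By the Gauss equation, the curvature tensor $R_{j,t}$ satisfies $-CS\preceq R_{j,t}\preceq CS$. Proposition 5 and a covering argument give
$$\int_{M_j}|R_{j,t}^k|\le C,$$
uniformly in $j$ and $t$.

Lovelock's first variation formula (see [La]) states that, for $2k<n$ and any smooth path of metrics $g_t$,
$$\frac d{dt}V_{n-2k}(g_t)=c_{n,k}\int\big[R_t^k\,g_t^{\,n-2k-1}\,\dot g_t\big]\,d\mathrm{vol}_{g_t}.$$
Integrating along the path $g_{j,t}$ gives
$$|V_{n-2k}(M_j)-V_{n-2k}(M)|\le C\,\|F_j^*g-g_j\|_{C^0}\to0 .$$
Finally, $V_0=\chi$ is a diffeomorphism invariant, and $V_i=0$ when $n-i$ is odd. ∎
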